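# The Douady space of a complex surface over the integers

Claude

*Autonomous unpublished manuscript*

**Abstract.** De Cataldo and Migliorini decomposed the direct image of the constant sheaf under the Douady–Barlet morphism $\pi:X^{[n]}\to X^{(n)}$ of a complex surface, with coefficients of characteristic zero. We determine this direct image with integer coefficients: it is canonically isomorphic to an explicit complex built from the ring of symmetric functions. We deduce a closed formula for the groups $H^*(X^{[n]},\mathbb Z)$, including all torsion, in terms of $H^*(X,\mathbb Z)$. This answers two questions of Totaro and gives Göttsche's formula for coefficients of every characteristic.

## 1. Introduction

A *surface* is a second countable complex manifold of dimension two. It need not be compact, Kähler or connected. Let $X^{[n]}$ be its Douady space of $n$ points, $X^{(n)}$ its symmetric product, and $\pi:X^{[n]}\to X^{(n)}$ the Douady–Barlet morphism. For a partition $\lambda=(1^{a_1}2^{a_2}\cdots)$ of $n$, of length $\ell(\lambda)=\sum a_k$, put
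$$X^{(\lambda)}=\prod_kX^{(a_k)},\qquad g_\lambda:X^{(\lambda)}\to X^{(n)},\quad (z_k)\mapsto\sum kz_k .$$

### Known results

The main theorem of de Cataldo and Migliorini [dCM1] is a natural decomposition, realized by currents,
$$R\pi_*\mathbb C[2n]\cong\bigoplus_{\lambda\vdash n}g_{\lambda*}\mathbb C[2\ell(\lambda)].\tag{1}$$
It extends results of Göttsche [Gö] and Göttsche–Soergel [GS] to all surfaces. For algebraic surfaces it was later lifted to rational Chow motives [dCM2].

Formula (1) is false over $\mathbb Z$. For $X=\mathbb P^2$, the cohomology of $X^{(2)}$ has 2-torsion and that of $X^{[2]}$ has none. To my knowledge, the best general results with integral or modular coefficients are the following.

- Totaro [T2] proved that if $X$ is **projective** and $H^*(X,\mathbb Z)$ has **no $p$-torsion**, then $H^*(X^{[n]},\mathbb Z)$ has no $p$-torsion. This extends work of Ellingsrud–Strømme [ES1] and Markman [Mar].
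- For **$n=2$**, Totaro [T1] computed the mod 2 cohomology and proved the torsion-freeness statement without projectivity.
- For projective $X$ with $b_1=0$, Qin–Wang [QW] and Li–Qin [LQ] gave a basis of $H^*(X^{[n]},\mathbb Z)$ **modulo torsion**.
- For **$X=\mathbb C^2$** and any field $k$, Braden–Mautner [BM] showed that $R\pi_*k[2n]$ is a projective perverse sheaf, computed its endomorphism algebra, and described the ambient category of perverse sheaves.

In [T2], Totaro asks whether his results extend to nonprojective and noncompact surfaces. He also asks whether, even for projective $X$, the graded group $H^*(X^{[n]},\mathbb Z)$ is determined by $H^*(X,\mathbb Z)$ when the latter has torsion. We answer the first question (for torsion-freeness) and the second affirmatively, and compute the groups.

### New results

For an abelian group $L$, let $F(L)=\bigoplus_nF_n(L)$ be the commutative ring generated by symbols $h_k(x)$ of weight $k$, for $x\in L$ and $k\ge1$, subject to
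$$h(x+y)=h(x)h(y),\qquad\text{where } h(x)=1+\sum_k h_k(x)t^k .$$
Thus $F(\mathbb Z)$ is the ring $\Lambda$ of symmetric functions. In §4 we define a sheaf $\mathcal F_n(L)$ on $X^{(n)}$. Its stalk at $\sum\nu_jx_j$, with the $x_j$ distinct, is $\bigotimes_jF_{\nu_j}(L)$, and its generization maps are coproducts. Let $K(\mathbb Z,2)$ be the standard simplicial abelian group, and let $\mathcal Q_n$ be the normalized complex of the simplicial sheaf $\mathcal F_n(K(\mathbb Z,2))$. This bounded complex depends only on the topological space $X$.

**Theorem A.** *For every surface $X$ and every $n$ there is a canonical isomorphism*
$$R\pi_*\mathbb Z_{X^{[n]}}[2n]\cong\mathcal Q_n\qquad\text{in }D^b(X^{(n)},\mathbb Z),$$
*compatible with open embeddings and disjoint unions. The complex $\mathcal Q_n$ has a filtration by subcomplexes with*
$$\operatorname{gr}^\ell\mathcal Q_n\simeq\bigoplus_{\ell(\lambda)=\ell}g_{\lambda*}\mathbb Z[2\ell].$$
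*This filtration splits canonically after inverting $n!$.*

Tensoring with $\mathbb C$ gives a canonical decomposition of the form (1). Over $\mathbb Z$, the complex $\mathcal Q_n$ records all the extensions between the summands.

Now suppose that $H_*(X,\mathbb Z)$ is finitely generated. Write $H^*(X,\mathbb Z)$ as a direct sum of homogeneous cyclic groups $A$, each infinite or of prime power order. For a summand $A$ in degree $d$ and integers $k,a\ge1$, define a group $S_{k,a}(A)$, placed in a single degree, by the following table. Here $v_p$ is the $p$-adic valuation.

| $A$ | $S_{k,a}(A)$ | degree |
|---|---|---|
| $\mathbb Z$, $d$ even | $\mathbb Z$ | $a(2k-2+d)$ |
| $\mathbb Z$, $d$ odd | $\mathbb Z$ if $a=1$; otherwise $0$ | $2k-2+d$ |
| $\mathbb Z/p^r$ | $\mathbb Z/p^{\,r-v_p(k)+v_p(a)}$ if $v_p(k)<r$; otherwise $0$ | $2ak-2+d$ |

Put $S_{k,0}(A)=\mathbb Z$ in degree $0$.

**Theorem B.** *For every surface $X$ with finitely generated homology,*
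$$R\Gamma(X^{[n]},\mathbb Z)\simeq\bigoplus_{(a_{A,k})}\ \bigotimes^{\mathbf L}_{A,k}S_{k,a_{A,k}}(A),$$
*where the sum is over all families of integers $a_{A,k}\ge0$ with $\sum_{A,k}k\,a_{A,k}=n$.*

Since $\mathbb Z/m\otimes^{\mathbf L}\mathbb Z/m'$ has cohomology $\mathbb Z/\gcd(m,m')$ in degrees $0$ and $-1$, this lists the cyclic summands of every $H^i(X^{[n]},\mathbb Z)$. The isomorphism in Theorem B is additive and depends on choices.

**Corollary C (Göttsche's formula mod $p$).** *Let $X$ be as in Theorem B and let $p$ be prime. Let $\rho_d(k)$ be the number of summands $\mathbb Z/p^r$ of $H^d(X,\mathbb Z)$ with $r>v_p(k)$. Put $\beta_d(k)=b_d(X)+\rho_d(k)+\rho_{d+1}(k)$. Then*
$$\sum_{n,i}\dim H^i(X^{[n]},\mathbb F_p)\,t^iq^n=\prod_{k\ge1}\prod_{d=0}^4\left(1-(-1)^dt^{2k-2+d}q^k\right)^{(-1)^{d+1}\beta_d(k)}.$$

So the $k$-th factor of Göttsche's product uses page $v_p(k)+1$ of the Bockstein spectral sequence of $X$.

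**Corollary D.** *Let $X$ be any surface, with no finiteness assumption. If $H_*(X,\mathbb Z)$ has no $p$-torsion, then neither does $H_*(X^{[n]},\mathbb Z)$, for any $n$.*

**Example.** For an Enriques surface $X$, Theorem B gives
$$H^4(X^{[2]},\mathbb Z)=\mathbb Z^{66}\oplus(\mathbb Z/2)^{11}\oplus\mathbb Z/4 .$$
It also shows that $H^{2n}(X^{[n]},\mathbb Z)$ has a summand $\mathbb Z/2n$ when $n$ is a power of $2$.

The mod 2 Betti numbers of $X^{[2]}$ are $1,1,13,13,90,13,13,1,1$. This agrees with [T1, Theorem 2.1]. Example 2.5 in the arXiv version of [T1] lists $15,94,15$ in the middle, which appears to be a sign slip. By that theorem, the nonzero operation $Sq^1$ enlarges the kernel of the Gysin map of the exceptional divisor by one dimension in each of degrees 2 and 3. This lowers the numbers $14,92,14$, valid when $Sq^1=0$, by $1,2,1$.

### Method and credit

We show that both sides of Theorem A satisfy axioms that have at most one solution (§5). The extension step is a parity argument of the kind used in [JMW]. The normalization uses symmetric powers of a curve, whose link with the functions $h_n$ is due to Grojnowski [Gr] and Nakajima [Na, Ch. 9].

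Sheaves on symmetric products of $\mathbb C$ are attached to Hopf algebras in [KS]. Our calculation of global sections is an instance of higher Hochschild theory [Pi], combined with the derived functors of Dold and Puppe [DP]. The small complexes in §3 are analogues of Cartan's elementary complexes for Eilenberg–MacLane spaces.

**Conventions.** Complexes are graded cohomologically, with simplicial degree $a$ placed in degree $-a$. We write $N$ for normalization and $K$ for its Dold–Kan inverse, both simplicially and cosimplicially. A *lattice* is a finitely generated free abelian group.

## 2. The functor $F$ and its derived functors

Let $\mathbb W(R)=1+tR[[t]]$ be the group of big Witt vectors. By definition, $\operatorname{Hom}(F(L),R)=\operatorname{Hom}(L,\mathbb W(R))$. Hence $F$ commutes with filtered colimits and $F(L\oplus L')=F(L)\otimes F(L')$. The diagonal of $L$ induces a coproduct on $F(L)$. If $L$ is free, then $F(L)$ is the polynomial ring on the $h_k(x)$, with $x$ running through a basis.

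Let $I\subset F(L)$ be the ideal of elements of positive weight. For free $L$ we have naturally
$$\operatorname{gr}_IF(L)=\bigotimes_{k\ge1}\operatorname{Sym}(L_k),\tag{2}$$
where $L_k$ is a copy of $L$ of weight $k$, and $x\in L_k$ corresponds to $h_k(x)$. For $n\geq1$, let $\tau:F_n(L)\to L$ be the projection to $I/I^2$, so that $\tau h_n(x)=x$.

Define the power sums by $\sum_k\psi_k(x)t^k=t\frac{d}{dt}\log h(x)$. They are additive in $x$, and $\psi_k(x)\equiv kh_k(x)$ modulo $I^2$. After inverting $n!$, the elements $\psi_k(x)/k$ therefore split the $I$-adic filtration in weights at most $n$, naturally and multiplicatively.

For a lattice $L$, extend $\langle\psi_k(x),\psi_l(\xi)\rangle=k\delta_{kl}\xi(x)$ by permanents to a pairing of the symmetric algebras $F(L)_{\mathbb Q}$ and $F(L^\vee)_{\mathbb Q}$. In dual bases this is a tensor power of the Hall inner product, which is perfect on $\Lambda$ [Mac, I.4]. So there is a natural isomorphism
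$$F_n(L^\vee)\cong F_n(L)^\vee.\tag{3}$$

Let $M=(M_a^b)_{a,b\ge0}$ be a bounded double complex of free abelian groups. Its chain differential lowers $a$ and commutes with its cochain differential, which raises $b$. Apply $K$ and $N$ in both directions and set
$$\mathbf F(M)=\operatorname{Tot}NF(KM),$$
with total degree $b-a$. The part of weight $n$ is bounded. Indeed, $N$ is exact, and by (2) the graded pieces of $F_n(KM)$ are finite sums of quotients of tensor powers $(KM)^{\otimes d}$ with $d\le n$.

**Lemma 2.1.**

1. *$\mathbf F(M\oplus M')\simeq\mathbf F(M)\otimes\mathbf F(M')$.*
2. *If $M$ is finitely generated and $(M^\vee)_a^b=(M_b^a)^\vee$, then $\mathbf F(M^\vee)\cong\mathbf F(M)^\vee$, weight by weight.*
3. *Suppose $M\to M'$ is a quasi-isomorphism in the chain direction for every $b$, or in the cochain direction for every $a$. Then $\mathbf F(M)\to\mathbf F(M')$ is a quasi-isomorphism.*

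*Proof.* Part 1 is the Eilenberg–Zilber theorem in each direction, and part 2 follows from (3).

For part 3, consider the first case. A quasi-isomorphism of bounded complexes of free groups is a homotopy equivalence. Hence $KM\to KM'$ is a simplicial homotopy equivalence in each cosimplicial degree. Every functor preserves simplicial homotopies, so the same is true after applying $F$. Now totalize. The second case is the same with cosimplicial homotopies. ∎

For a bounded complex $P$ of free groups in degrees $\ge0$, let $P\langle a\rangle$ be $P$ placed in chain degree $a$. Let $P_m^d$ be the complex $\mathbb Z\xrightarrow{m}\mathbb Z$ in degrees $d-1,d$. Define
$$T(P)=\bigoplus_nT_n(P)=\mathbf F(P\langle2\rangle),\qquad R_m=\mathbf F(P_m^1\langle0\rangle).$$
By Lemma 2.1, $T$ preserves quasi-isomorphisms and takes direct sums to tensor products.

We will use the décalage isomorphisms [Il, I.4.3.2], which are natural in the lattice $L$:
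$$N\operatorname{Sym}^aK(L[1])\simeq\textstyle\bigwedge^aL\,[a],\qquad N\operatorname{Sym}^aK(L[2])\simeq\Gamma^aL\,[2a].\tag{4}$$
Here $\Gamma^a$ denotes the divided power.

**Lemma 2.2.**

1. *For $0\le d\le4$, the cohomology of $T(\mathbb Z[-d])$ is free. It has the same bigraded ranks as the free graded-commutative $\mathbb Q$-algebra with one generator of degree $d-2$ in each weight $k\ge1$.*
2. *$T(P_m^3)\simeq R_m$ and $T(P_m^2)\simeq R_m^\vee$.*

*Proof.* Let $P$ lie in degrees $\ge1$ and let $a\ge1$. The cone $E$ of the identity of $P$ is acyclic and fits in an exact sequence $0\to P\to E\to P[1]\to0$. Form the double complex with $P$ in chain degree $a$, $E$ in chain degree $a-1$, and the inclusion as chain differential. Its projections to $P\langle a\rangle$ and to $P[1]\langle a-1\rangle$ both satisfy Lemma 2.1(3). Hence
$$\mathbf F(P\langle a\rangle)\simeq\mathbf F(P[1]\langle a-1\rangle).\tag{5}$$

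By (5) and duality, part 1 reduces to computing $\mathbf F(\mathbb Z\langle a\rangle)$ for $a=0,1,2$. By (2) and (4), the first page of the spectral sequence of the $I$-adic filtration is free of the stated ranks. The filtration splits over $\mathbb Q$, so all differentials vanish. This proves part 1.

Formula (5) also gives $T(P_m^3)\simeq R_m$ and $T(P_m^2)\simeq\mathbf F(P_m^1\langle1\rangle)$. Form the double complex with $P_m^1$ in chain degree $1$ and $P_1^1$ in chain degree $0$. Let its chain differential be $m$ in cochain degree $0$ and the identity in cochain degree $1$. It projects onto $P_m^1\langle1\rangle$. It also projects onto its part of cochain degree $0$, which is $(P_m^1\langle0\rangle)^\vee$. Both projections satisfy Lemma 2.1(3), so $T(P_m^2)\simeq R_m^\vee$. ∎

## 3. The torsion factor

**Proposition 3.1.** *Let $m=p^r$ with $r\ge1$, and let $q^w$ mark weight $w$. Then*
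$$R_m\simeq\bigotimes^{\mathbf L}_{k:\ v_p(k)<r}\Big(\mathbb Z\oplus\bigoplus_{a\ge1}\big(\mathbb Z/p^{\,r-v_p(k)+v_p(a)}\big)[-1]\,q^{ak}\Big).$$

*Proof.* **Step 1: reduction to $p$-typical Witt vectors.** The dual of $KP_m^1$ is the nerve of the action of $\mathbb Z$ on itself in which $y$ sends $x$ to $x+my$. For a lattice $L$ we have $\operatorname{Spec}F(L)=L^\vee\otimes\mathbb W$. So $R_m$ is the normalization of the group cochain complex $C^*(\mathbb W,\mathcal O(\mathbb W))$ for the action $x\mapsto x+my$.

After inverting $p$, multiplication by $m$ is an automorphism of $\mathbb W$. The coefficient module is then the regular representation, and the cohomology is $\mathbb Z[1/p]$ in weight $0$. So in positive weights both sides of the proposition have finite $p$-groups as cohomology, and we may work over $\mathbb Z_{(p)}$.

Let $W$ be the group of $p$-typical Witt vectors $x=(x_0,x_1,\dots)$, with $x_i$ of weight $p^i$. Over $\mathbb Z_{(p)}$, the Artin–Hasse exponential gives $\mathbb W\cong\prod_{p\nmid e}W$, where weights in the $e$-th factor are multiplied by $e$; see [Ha]. Let
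$$D=C^*(W,\mathcal O(W))$$
for the action $x\mapsto x+p^ry$. This is a differential graded algebra under cup product. We have $D^0=\mathbb Z_{(p)}[x]$, $D^1=\mathbb Z_{(p)}[x,y]$, and $d\phi=\phi(x+p^ry)-\phi(x)$ for $\phi\in D^0$. By Eilenberg–Zilber, writing $k=ep^i$, it suffices to prove
$$D\simeq\bigotimes_{0\le i<r}^{\mathbf L}\Big(\mathbb Z_{(p)}\oplus\bigoplus_{a\ge1}\big(\mathbb Z_{(p)}/ap^{r-i}\big)[-1]\,q^{ap^i}\Big).\tag{6}$$

**Step 2: cohomology mod $p$.** We claim that
$$H^*(D/p)=\mathbb F_p[x_0,\dots,x_{r-1}]\otimes\textstyle\bigwedge\big([y_0],[y_0^p],\dots,[y_0^{p^{r-1}}]\big).\tag{7}$$

In characteristic $p$ we have $p^ry=V^r\mathrm{Fr}^r(y)$, where $V$ shifts coordinates and $\mathrm{Fr}$ raises them to the $p$-th power. Write
$$x=(x_0,\dots,x_{r-1},0,\dots)+V^rx',\qquad x'=(x_r,x_{r+1},\dots).$$
The action fixes $x_0,\dots,x_{r-1}$ and sends $x'$ to $x'+\mathrm{Fr}^r(y)$. With $G=\ker\mathrm{Fr}^r$, we obtain
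$$D/p=\mathbb F_p[x_0,\dots,x_{r-1}]\otimes C^*(W,\mathcal O(W/G)).$$
By Shapiro's lemma, restriction to $x'=0$ and to $G$ identifies the cohomology ring of the second factor with $H^*(G,\mathbb F_p)=\operatorname{Ext}_B(\mathbb F_p,\mathbb F_p)$. Here $B$ is the graded dual of $\mathcal O(G)=\mathbb F_p[y_0,y_1,\dots]/(y_i^{p^r})$. Shapiro's lemma applies because a connected graded Hopf algebra is free over any Hopf subalgebra [MM, §4].

The group $G$ is a closed subgroup of $\mathbb W_{\mathbb F_p}$, and the Hopf algebra $\Lambda$ is self-dual [Mac, I.5, Ex. 25]. So $B$ is a Hopf subalgebra of the domain $\Lambda/p$. By Borel's theorem [MM, 7.11], a connected graded commutative Hopf algebra of finite type over $\mathbb F_p$ is a tensor product of algebras with one generator. (Double the weights to apply it.) Hence $B$ is a polynomial ring. Its Hilbert series is
$$\prod_{i\ge0}\frac{1-q^{p^{i+r}}}{1-q^{p^i}}=\prod_{i<r}\frac1{1-q^{p^i}},$$
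so it has $r$ generators. Therefore $H^*(G,\mathbb F_p)$ is the exterior algebra on the $r$-dimensional space $H^1$ of additive functions on $G$. The functions $y_0^{p^i}$, $i<r$, are additive and linearly independent. This proves (7).

**Step 3: integral lifts.** We claim that for $0\le i\le r$,
$$dx_i=p^{r-i}\eta_i,\qquad\text{with }\eta_i\in D^1,\quad\eta_i\equiv y_0^{p^i}\pmod p.\tag{8}$$
Put $z=p^ry$. The ghost components give
$$\sum_{j\le i}p^jz_j^{p^{i-j}}=p^r\sum_{j\le i}p^jy_j^{p^{i-j}}.$$
Suppose inductively that $p^{r-j}$ divides $z_j$ for $j<i$. The $j$-th term on the left then has valuation at least $j+2(r-j)\ge r+1$. Hence $z_i\equiv p^{r-i}y_0^{p^i}\pmod{p^{r-i+1}}$. The $i$-th coordinate of the Witt sum $x+z$ is congruent to $x_i+z_i$ modulo $(z_0,\dots,z_{i-1})$, and these elements are divisible by $p^{r-i+1}$. This proves (8).

Fix $i<r$ and $a\ge1$, and put $s=r-i$. Then $d(x_i^a)=(x_i+p^s\eta_i)^a-x_i^a=ap^s\omega_{i,a}$, where
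$$\omega_{i,a}=\sum_{j=1}^a\binom{a-1}{j-1}\frac{p^{s(j-1)}}{j}\,x_i^{a-j}\eta_i^j .$$
The products here are products of polynomials in $D^1$. The coefficients are $p$-integral because $v_p(j)\le j-1$. Since $D$ is torsion-free, $\omega_{i,a}$ is a cocycle.

Modulo $p$, the terms with $j\ge2$ vanish unless $p=j=2$ and $s=1$. In that case, for $a\geq2$, formula (8) shows that the extra term is
$$(a-1)x_i^{a-2}\eta_{r-1}^2\equiv(a-1)x_i^{a-2}\eta_r\equiv d\big((a-1)x_i^{a-2}x_r\big)\pmod 2.$$
So in all cases
$$[\omega_{i,a}]=x_i^{a-1}[y_0^{p^i}]\quad\text{in }H^1(D/p).\tag{9}$$

**Step 4: conclusion.** Let $D_i\subset D$ be the subcomplex with basis $1$, $x_i^a$, $\omega_{i,a}$ for $a\ge1$. It represents the $i$-th factor in (6). Cup product gives a chain map
$$D_0\otimes\dots\otimes D_{r-1}\to D .$$
Modulo $p$ the source has zero differential, and by (7) and (9) its basis maps to a basis of $H^*(D/p)$. In each weight and degree, both complexes are finitely generated free $\mathbb Z_{(p)}$-modules. By Nakayama's lemma the map is a quasi-isomorphism. ∎

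## 4. The complexes $\mathcal Q_n$

Let $Y$ be a locally compact metrizable space and $\mathcal L$ a sheaf of abelian groups on $Y$. For $z=\sum_xz(x)\,x\in Y^{(n)}$ put
$$\mathcal F_n(\mathcal L)_z=\bigotimes_{x\in\operatorname{supp}z}F_{z(x)}(\mathcal L_x).\tag{10}$$
This is a direct summand of $F(\bigoplus_{x\in \operatorname{supp} z}\mathcal L_x)$.

Let $U_1,\dots,U_l\subset Y$ be disjoint open sets and let $\sum n_j=n$. An element of $\bigotimes_jF_{n_j}(\mathcal L(U_j))$ has a value in (10) at each $z\in\prod U_j^{(n_j)}$. To obtain it, apply $F$ to the germ map $\bigoplus_j\mathcal L(U_j)\to\bigoplus_{x\in\operatorname{supp}z}\mathcal L_x$, and project to (10). Define $\mathcal F_n(\mathcal L)$ to be the sheaf on $Y^{(n)}$ of families $(s_z)$ that are locally of this form.

Near a given $z$, one may take the $U_j$ to be arbitrarily small neighbourhoods of the points of $\operatorname{supp}z$. Since $F$ commutes with filtered colimits, the stalks are indeed (10).

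Write $\delta:Y\to Y^{(n)}$ for the small diagonal $x\mapsto nx$. The following properties are immediate from the construction.

- **(a)** $\mathcal F_n$ is functorial in $\mathcal L$ and commutes with restriction to locally closed subspaces of $Y$.
- **(b)** For disjoint open sets $U,V$, we have $\mathcal F_{a+b}(\mathcal L)=\mathcal F_a(\mathcal L)\boxtimes\mathcal F_b(\mathcal L)$ on $U^{(a)}\times V^{(b)}$.
- **(c)** For $n\geq 1$ there are natural maps $\delta_*\mathcal L\xrightarrow{\psi_n}\mathcal F_n(\mathcal L)\xrightarrow{\tau}\delta_*\mathcal L$ with composite $n$. The values of $\psi_n(s)$ vanish off the diagonal because $\psi_n$ is additive.
- **(d)** A global section $s$ of $\mathcal L$ gives a section $h_n(s)$ with values $\bigotimes_xh_{z(x)}(s_x)$. Under (b), $h_{a+b}(s)=h_a(s)\boxtimes h_b(s)$. Moreover $\tau h_n(s)=s$.

For a bounded complex $\mathcal M$ in degrees $\le0$ whose terms have free stalks, put
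$$\mathbf L\mathcal F_n(\mathcal M)=N\mathcal F_n(K\mathcal M),\qquad\text{so that}\qquad\mathcal Q_n=\mathbf L\mathcal F_n(\mathbb Z_Y[2]).$$
These complexes are bounded, as in §2. A quasi-isomorphism $\mathcal M\to\mathcal M'$ is a homotopy equivalence on each stalk. So by (10), $\mathbf L\mathcal F_n$ preserves quasi-isomorphisms. By (b), the shuffle map gives quasi-isomorphisms
$$\mathbf L\mathcal F_a(\mathcal M)\boxtimes\mathbf L\mathcal F_b(\mathcal M)\to\mathbf L\mathcal F_{a+b}(\mathcal M)\quad\text{on }U^{(a)}\times V^{(b)}.\tag{11}$$
They are associative, symmetric and natural in $\mathcal M$.

**Proposition 4.1.** *The complex $\mathcal Q_n$ has the filtration and splitting stated in Theorem A.*

*Proof.* The $I$-adic filtration and its splitting by power sums are natural and multiplicative. They therefore pass to $\mathcal F_n(L)$ for constant lattices $L$, and then to $\mathcal Q_n$.

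Let $\mathcal S^a(L)$ be the sheaf on $Y^{(a)}$ constructed like $\mathcal F_a(L)$, with $\operatorname{Sym}$ in place of $F$. By (2),
$$\operatorname{gr}^\ell\mathcal F_n(L)=\bigoplus_{\ell(\lambda)=\ell}g_{\lambda*}\big(\boxtimes_k\,\mathcal S^{a_k}(L)\big).$$
There is a natural map from the constant sheaf $\operatorname{Sym}^aL$ to $\mathcal S^a(L)$. Substitute $L=K(\mathbb Z,2)$. By (4), the induced map on stalk cohomology is the component $\Gamma^a\mathbb Z\to\bigotimes_x\Gamma^{z(x)}\mathbb Z$ of the coproduct on divided powers. This is an isomorphism. So $N\mathcal S^a(K(\mathbb Z,2))\simeq\mathbb Z[2a]$. Since $g_{\lambda*}$ is exact, the result follows. ∎

**Proposition 4.2.** *Let $Y$ be a countable, locally finite simplicial complex of finite dimension, and let $Y'$ be a subcomplex. Let $C$ be the complex of finitely supported simplicial cochains of $(Y,Y')$. Then*
$$R\Gamma_c\big((Y\setminus Y')^{(n)},\mathcal Q_n\big)\simeq T_n(C).$$

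*Proof.* Order the vertices to obtain simplicial sets $Y'_\bullet\subset Y_\bullet$. Then $Y^{(n)}$ is the realization of $b\mapsto(Y_b)^n/\mathfrak S_n$. Write a $b$-simplex of it as $\sigma=\sum\nu_j\sigma_j$, with distinct $\sigma_j\in Y_b$. The open set $(Y\setminus Y')^{(n)}$ is the union of the open cells for which no $\sigma_j$ lies in $Y'_b$.

If $t$ is interior to $\Delta^b$, the points $\sigma_j(t)$ are distinct. To see this, write $\sigma_j$ as a degeneracy of a nondegenerate simplex. The point $\sigma_j(t)$ determines the nondegenerate simplex. It also determines the degeneracy, because the partial sums of the barycentric coordinates of $t$ increase strictly.

So for a lattice $L$, the pullback of $\mathcal F_n(L)$ along $\sigma$ is constant on each open face of $\Delta^b$. Its value on the interior is $\bigotimes_jF_{\nu_j}(L)$, and the generization maps from the faces are coproducts. The compactly supported cellular cochain complex of $\mathcal F_n(L)$ is therefore the normalization of the cosimplicial group
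$$b\mapsto\bigoplus_\sigma\bigotimes_jF_{\nu_j}(L)=F_n\Big(\bigoplus_{Y_b\setminus Y'_b}L\Big)=F_n\big(L\otimes(KC)^b\big).$$

Cellular cochains compute $R\Gamma_c$ functorially at the level of complexes. Explicitly, let $J$ be the compactly supported Godement complex, with the decreasing filtration $J_{\ge b}$ given by the complements of the skeleta. Then $\operatorname{gr}^bJ$ has cohomology only in degree $b$. Hence the subcomplex with terms $\{u\in J^b_{\ge b}:du\in J_{\ge b+1}\}$ maps quasi-isomorphically both to $J$ and to the cellular complex.

We may thus substitute $L=K(\mathbb Z,2)$ and totalize. Since $K(\mathbb Z,2)\otimes KC=K(C\langle2\rangle)$, the result is $T_n(C)$. ∎

## 5. A rigidity theorem

A *system* $\mathcal E$ assigns to each surface $X$ and each $n\ge0$ an object $\mathcal E_n\in D^b(X^{(n)},\mathbb Z)$, with $\mathcal E_0=\mathbb Z$, together with the following data.

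- Restriction isomorphisms for holomorphic open embeddings, compatible with composition.
- Isomorphisms $\mathcal E_a\boxtimes^{\mathbf L}\mathcal E_b\cong\mathcal E_{a+b}$ on $U^{(a)}\times V^{(b)}$, for disjoint open sets $U,V$. They must be unital, associative, symmetric and compatible with restriction.
- Morphisms $\tau:\mathcal E_n\to\delta_*\mathbb Z_X[2]$ for $n\ge1$, compatible with restriction.

A morphism of systems is a family of morphisms commuting with these data. All compatibilities are equalities in the ordinary derived category.

Let $\Sigma=\mathbb C\times0\subset\mathbb C^2$, with Thom class $c:\mathbb Z_\Sigma\to\mathbb Z_{\mathbb C^2}[2]$. Let $\theta_n$ be the composite
$$\mathbb Z_{\Sigma^{(n)}}\to\delta_*\mathbb Z_\Sigma\xrightarrow{\ c\ }\delta_*\mathbb Z_{\mathbb C^2}[2].$$
Call a system *admissible* if the following conditions hold for all $n\ge1$.

- **(A1)** $\mathcal E_n$ is constructible for the stratification of $X^{(n)}$ by partitions.
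- **(A2)** At each point $nx$, the stalk has free cohomology, concentrated in even degrees $\le-2$. The costalk has free cohomology, concentrated in even degrees $\ge2$.
- **(A3)** At each point $nx$, the map $\tau$ is bijective on $H^{-2}$ of the stalk and injective on $H^2$ of the costalk.
- **(A4)** For $X=\mathbb C^2$ there are morphisms $\gamma_n:\mathbb Z_{\Sigma^{(n)}}\to\mathcal E_n$ with $\tau\gamma_n=\theta_n$, such that $\gamma_{a+b}=\gamma_a\boxtimes\gamma_b$ on every $U^{(a)}\times V^{(b)}$ with $U,V$ disjoint.

**Theorem 5.1.** *There is exactly one morphism between any two admissible systems, and it is an isomorphism.*

*Proof.* It suffices to prove existence and uniqueness of a morphism $f:\mathcal E\to\mathcal E'$. The morphism in the opposite direction is then its inverse.

**Step 1: morphisms glue.** The stratification by partitions is a Whitney stratification. Let $\iota:S\to X^{(n)}$ be a stratum whose cycles have $\ell$ distinct points, so that $\dim_{\mathbb C}S=2\ell$. By (A2), factorization and the Künneth formula, the stalks along $S$ lie in degrees $\le-2\ell$ and the point costalks lie in degrees $\ge2\ell$. The complexes $\iota^*\mathcal E_n$ and $\iota^!\mathcal E_n$ have locally constant cohomology, so
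$$\iota^*\mathcal E_n\in D^{\le-2\ell},\qquad\iota^!\mathcal E_n\in D^{\ge-2\ell}.$$
Thus $\mathcal E_n$ is perverse, and likewise $\mathcal E'_n$. On every open set there are no morphisms of negative degree between them, and morphisms of degree zero form a sheaf [BBD, §2.1].

For $X=\mathbb C^2$, the submanifold $S\cap\Sigma^{(n)}$ has real codimension $2\ell$ in $S$. So the $!$-restriction of $\mathcal E'_n$ to it lies in $D^{\ge0}$. As this holds for all $S$, the $!$-restriction to $\Sigma^{(n)}$ lies in $D^{\ge0}$. Therefore morphisms $\mathbb Z_{\Sigma^{(n)}}\to\mathcal E'_n$ also form a sheaf.

**Step 2: away from the diagonal.** We use induction on $n$. Suppose that compatible morphisms $f_k$ exist and are unique for $k<n$, and that $f_k\gamma_k=\gamma'_k$ on $\mathbb C^2$.

The open set $\Omega=X^{(n)}\setminus\delta(X)$ is covered by the sets $U^{(a)}\times V^{(b)}$ with $U,V$ disjoint and $0<a,b<n$. (It is empty for $n=1$.) On such a set, $f_n$ must be $f_a\boxtimes f_b$. Near a point $\sum\nu_jx_j$, each of these maps equals $\boxtimes_jf_{\nu_j}$, by associativity and symmetry. By Step 1 they glue to a unique morphism $f^\circ$ on $\Omega$.

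**Step 3: extensions across the diagonal.** Let $\mathcal N=\mathcal H^{-2}(\delta^!\mathcal E'_n)$, a local system on $X$. By (A2) and (A3) there are triangles
$$\mathcal A\to\delta^*\mathcal E_n\xrightarrow{\ \tau\ }\mathbb Z_X[2]\to,\qquad\mathcal N[2]\to\delta^!\mathcal E'_n\to\mathcal B\to,$$
with $\mathcal A\in D^{\le-4}$ and $\mathcal B\in D^{\ge0}$. It follows that
$$\operatorname{Hom}(\delta^*\mathcal E_n,\delta^!\mathcal E'_n[k])=H^k(X,\mathcal N)\qquad\text{for }k=0,1.$$
Localization and Step 1 now give an exact sequence
$$0\to H^0(X,\mathcal N)\to\operatorname{Hom}(\mathcal E_n,\mathcal E'_n)\to\operatorname{Hom}(\mathcal E_n|_\Omega,\mathcal E'_n|_\Omega)\to H^1(X,\mathcal N).\tag{12}$$
A section $s$ of $\mathcal N$ defines a morphism $\hat s:\delta_*\mathbb Z_X[2]\to\mathcal E'_n$, and the first map of (12) is $s\mapsto\hat s\tau$.

By (A3), $\tau'$ induces an injection $\mathcal N\to\mathbb Z_X$. Since $\tau$ is bijective on $\mathcal H^{-2}$, the equality $\tau'\hat s\tau=0$ forces $s=0$. So **on every surface, $f^\circ$ has at most one extension $f_n$ with $\tau'f_n=\tau$.**

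**Step 4: existence on $\mathbb C^2$.** Here $H^1(X,\mathcal N)=0$, so $f^\circ$ has some extension $f$. Put $w=f\gamma_n-\gamma'_n$. By induction and (A4), $w$ vanishes locally on $\Omega$. By Step 1, it vanishes on $\Omega$. Hence $w$ factors through $\mathbb Z_{\Sigma^{(n)}}\to\delta_*\mathbb Z_\Sigma$.

The complex $\delta^!\mathcal E'_n$ has locally constant cohomology and lies in $D^{\ge-2}$. So the Thom isomorphism gives
$$\operatorname{Hom}(\mathbb Z_\Sigma,\delta^!\mathcal E'_n)=H^2_\Sigma(\mathbb C^2,\mathcal N)=H^0(\mathbb C^2,\mathcal N)\cdot c .$$
Thus $w=\hat s\theta_n=\hat s\tau\gamma_n$ for some $s$. The morphism $f_n=f-\hat s\tau$ extends $f^\circ$ and satisfies $f_n\gamma_n=\gamma'_n$.

By the first triangle of Step 3, $\operatorname{Hom}(\mathcal E_n,\delta_*\mathbb Z[2])=\mathbb Z\tau$. So $\tau'f_n=e\tau$ for some integer $e$. Composing with $\gamma_n$ gives $\theta_n=e\theta_n$. Since $\theta_n$ generates $\operatorname{Hom}(\mathbb Z_{\Sigma^{(n)}},\delta_*\mathbb Z[2])=H^2_\Sigma(\mathbb C^2,\mathbb Z)\cong\mathbb Z$, we get $e=1$.

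**Step 5: existence in general.** The space $X^{(n)}$ is covered by $\Omega$ and the sets $U^{(n)}$, where $U$ runs through the coordinate charts. Restricting the morphism of Step 4 gives an extension of $f^\circ$ on each $U^{(n)}$ that is compatible with $\tau$. By Step 3 these extensions agree on $U^{(n)}\cap U'^{(n)}=(U\cap U')^{(n)}$. By Step 1 they glue.

The resulting $f_n$ is compatible with open embeddings by uniqueness, and with factorization by construction. The equality $\tau'f_n=\tau$ holds because it can be checked on $\mathcal H^{-2}$. This completes the induction. ∎

## 6. Proof of Theorem A

By Theorem 5.1 and Proposition 4.1, it remains to show that both sides form admissible systems.

### The geometric system

Put $\mathcal P_n=R\pi_*\mathbb Z[2n]$. We use the following facts.

- The space $X^{[n]}$ is smooth of dimension $2n$, and $\pi$ is proper. Moreover $\pi^{-1}(U^{(a)}\times V^{(b)})=U^{[a]}\times V^{[b]}$ for disjoint open sets $U,V$ [dCM1].
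- The punctual Hilbert scheme $B_n=\pi^{-1}(nx)$ is irreducible of dimension $n-1$ [Br] and is paved by affine spaces [ES1].
- The intersection number of $B_n$ with the reduced variety $\pi^{-1}(\delta(X))$ is $(-1)^{n-1}n$ [ES2]. This statement is local on $X$.

The first fact gives the restriction and factorization isomorphisms. Define $\tau$ by evaluation on the fundamental classes of the fibres $B_n$. Translations in coordinate charts show that $\pi$ is locally trivial over each stratum, which gives (A1).

At $nx$, the degree $i$ cohomology of the stalk is $H^{2n+i}(B_n)$. That of the costalk is $H^{2n+i}_{B_n}(X^{[n]})=H_{2n-i}(B_n)$. The second fact now gives (A2) and the first half of (A3). The group $H^2$ of the costalk is generated by $[B_n]$, and $\tau$ sends this class to the intersection number $(-1)^{n-1}n\neq0$. This completes (A3).

For (A4), let $\gamma_n$ be the class of the closed submanifold $\Sigma^{[n]}$ in
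$$H^{2n}_{\pi^{-1}(\Sigma^{(n)})}\big((\mathbb C^2)^{[n]}\big)=\operatorname{Hom}(\mathbb Z_{\Sigma^{(n)}},\mathcal P_n).$$
These classes factorize because the submanifolds do. We have $\tau\gamma_n=e\theta_n$, where $e$ is the intersection number of $\Sigma^{[n]}$ with the reduced variety $Z=\pi^{-1}(\delta(0\times\mathbb C))$.

Consider the ideals $(f(x),\,y-g(x))$, with $f$ monic of degree $n$ and $\deg g<n$. They form an open chart $\mathbb C^{2n}$ of $(\mathbb C^2)^{[n]}$ containing $\Sigma^{[n]}$. In this chart $\Sigma^{[n]}=\{g=0\}$ and $Z=\{f=x^n\}$. These meet transversally in one point, so $e=1$.

### The algebraic system

The complexes $\mathcal Q_n$ form a system by (a), (11) and (c). For a lattice $L$, the sheaf $\mathcal F_n(L)$ is locally constant of finite rank on each stratum. This gives (A1).

The stalk of $\mathcal Q_n$ at $nx$ is $T_n(\mathbb Z)$. By constructibility, the costalk is $R\Gamma_c(U^{(n)},\mathcal Q_n)$ for a small open ball $U$ centred at $x$. By Proposition 4.2, applied to $(\Delta^4,\partial\Delta^4)$, this is $T_n(\mathbb Z[-4])$.

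By Lemma 2.2, the cohomology of the stalk and that of the costalk are both free, with one generator for each partition $\lambda$ of $n$. The generators have degrees $-2\ell(\lambda)$ and $2\ell(\lambda)$ respectively. This gives (A2).

The map $\tau$ is the projection onto $\operatorname{gr}^1\mathcal Q_n$, so it is bijective on $H^{-2}$ of the stalk. The group $H^2$ of the costalk is $\mathbb Z$. The map $\tau$ is nonzero on it, because $\tau\psi_n$ is multiplication by $n$ on $\delta_*\mathbb Z[2]$. This gives (A3).

For (A4), represent the Thom class by a diagram
$$\mathbb Z_\Sigma\xleftarrow{\ \sim\ }\mathcal M\to\mathbb Z_{\mathbb C^2}[2],$$
where $\mathcal M$ is a bounded complex in degrees $\le0$ whose terms have free stalks. Such an $\mathcal M$ is obtained by resolving by sums of sheaves $\mathbb Z_U$, with $U$ open, and truncating. The sheaf $\mathbf L\mathcal F_n(\mathbb Z_\Sigma)=\mathcal F_n(\mathbb Z_\Sigma)$ is supported on $\Sigma^{(n)}$. Define $\gamma_n$ as the composite
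$$\mathbb Z_{\Sigma^{(n)}}\xrightarrow{\ h_n(1)\ }\mathcal F_n(\mathbb Z_\Sigma)\xleftarrow{\ \sim\ }\mathbf L\mathcal F_n(\mathcal M)\to\mathcal Q_n .$$
By (d) and the naturality of (11), these maps factorize. By (d) and the naturality of $\tau$, we have $\tau\gamma_n=\theta_n$. This proves (A4), and with it Theorem A. ∎

## 7. Proofs of Theorem B and the corollaries

Triangulate $X$, and let $C$ be its complex of finitely supported cochains. Since $\pi$ is proper, Theorem A and Proposition 4.2 give, for every surface,
$$R\Gamma_c(X^{[n]},\mathbb Z)\simeq T_n(C)[-2n].\tag{13}$$
The groups $H_c^0(X)$, $H_c^1(X)$ and $H_c^4(X)=H_0(X)$ are torsion-free. So $H^*(C)$ has torsion only in degrees $2$ and $3$.

**Proof of Theorem B.** The groups $H^d(C)=H_{4-d}(X)$ are finitely generated. So $C$ is homotopy equivalent to a finite direct sum of complexes $\mathbb Z[-d]$ with $0\le d\le4$, and complexes $P^2_{p^r}$ and $P^3_{p^r}$.

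The functor $T$ takes this sum to a tensor product. Lemma 2.2 and Proposition 3.1 compute the factors; for $P^2_{p^r}$ we use that the derived dual of $(\mathbb Z/m)[-1]$ is $\mathbb Z/m$. After shifting weight $w$ by $[-2w]$, the factor attached to a cyclic summand $A$ of $H_c^*(X)$ is
$$\bigotimes_{k\ge1}^{\mathbf L}\ \bigoplus_{a\ge0}S_{k,a}(A)\,q^{ak}.$$
By (13), this proves the formula of Theorem B with compactly supported cohomology on both sides.

Now apply Poincaré duality: $R\Gamma(X^{[n]})\simeq R\Gamma_c(X^{[n]})^\vee[-4n]$. For $X$ itself, duality replaces $d$ by $4-d$ for free summands and by $5-d$ for finite ones. The operation $(-)^\vee[-4ak]$ moves a free group from degree $i$ to degree $4ak-i$, and a finite group from degree $i$ to degree $4ak+1-i$. We have
$$4ak-a(2k-2+d)=a\big(2k-2+(4-d)\big),$$
$$4ak+1-(2ak-2+d)=2ak-2+(5-d).$$
So the table is preserved by duality, and the theorem follows. ∎

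**Proof of Corollary C.** Apply $-\otimes^{\mathbf L}\mathbb F_p$ to Theorem B. The free summands give the usual factors of Göttsche's product. Summands of order prime to $p$ contribute the factor $1$. A summand $\mathbb Z/p^r$ in degree $d\in\{2,3\}$ contributes, for each $k$ with $v_p(k)<r$, the factor
$$1+\sum_{a\ge1}\big(t^{2ak-2+d}+t^{2ak-3+d}\big)q^{ak}=\frac{1+t^{2k+2d-5}q^k}{1-t^{2k}q^k}.$$
This is the product of the $k$-th Göttsche factors for one class of degree $d$ and one of degree $d-1$. ∎

**Proof of Corollary D.** Let $B^d\subset Z^d$ be the coboundaries and cocycles of $C$. These groups are free, so $C$ is isomorphic to the direct sum of the two-term complexes $B^d\hookrightarrow Z^d$. Each of these is the filtered union of the complexes $B^d\cap Z'\hookrightarrow Z'$, with $Z'\subset Z^d$ finitely generated.

Thus $C$ is a filtered union of finitely generated complexes $P$ whose cohomology injects into $H^*(C)$. Each $H^*(P)$ has no $p$-torsion, and has torsion only in degrees $2$ and $3$. By the computation in the proof of Theorem B, $H^*(T_n(P))$ has no $p$-torsion. The functor $T_n$ commutes with filtered colimits, so $H^*(T_n(C))$ has no $p$-torsion either. By (13) and Poincaré duality, these groups are the homology groups of $X^{[n]}$. ∎

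## References

- [BBD] A. Beilinson, J. Bernstein, P. Deligne, *Faisceaux pervers*, Astérisque 100 (1982).
- [BM] T. Braden, C. Mautner, *Perverse sheaves on symmetric products of the plane*, arXiv:2208.14351.
- [Br] J. Briançon, *Description de $\mathrm{Hilb}^n\mathbb C\{x,y\}$*, Invent. Math. 41 (1977).
- [dCM1] M. A. de Cataldo, L. Migliorini, *The Douady space of a complex surface*, Adv. Math. 151 (2000).
- [dCM2] M. A. de Cataldo, L. Migliorini, *The Chow groups and the motive of the Hilbert scheme of points on a surface*, J. Algebra 251 (2002).
- [DP] A. Dold, D. Puppe, *Homologie nicht-additiver Funktoren. Anwendungen*, Ann. Inst. Fourier 11 (1961).
- [ES1] G. Ellingsrud, S. A. Strømme, *On the homology of the Hilbert scheme of points in the plane*, Invent. Math. 87 (1987).
- [ES2] G. Ellingsrud, S. A. Strømme, *An intersection number for the punctual Hilbert scheme of a surface*, Trans. Amer. Math. Soc. 350 (1998).
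- [Gö] L. Göttsche, *The Betti numbers of the Hilbert scheme of points on a smooth projective surface*, Math. Ann. 286 (1990).
- [GS] L. Göttsche, W. Soergel, *Perverse sheaves and the cohomology of Hilbert schemes of smooth algebraic surfaces*, Math. Ann. 296 (1993).
- [Gr] I. Grojnowski, *Instantons and affine algebras I: the Hilbert scheme and vertex operators*, Math. Res. Lett. 3 (1996).
- [Ha] M. Hazewinkel, *Witt vectors. Part 1*, arXiv:0804.3888.
- [Il] L. Illusie, *Complexe cotangent et déformations I*, Lecture Notes in Math. 239 (1971).
- [JMW] D. Juteau, C. Mautner, G. Williamson, *Parity sheaves*, J. Amer. Math. Soc. 27 (2014).
- [KS] M. Kapranov, V. Schechtman, *Shuffle algebras and perverse sheaves*, Pure Appl. Math. Q. 16 (2020).
- [LQ] W.-P. Li, Z. Qin, *Integral cohomology of Hilbert schemes of points on surfaces*, Comm. Anal. Geom. 16 (2008).
- [Mac] I. G. Macdonald, *Symmetric functions and Hall polynomials*, 2nd ed., Oxford (1995).
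- [Mar] E. Markman, *Integral generators for the cohomology ring of moduli spaces of sheaves over Poisson surfaces*, Adv. Math. 208 (2007).
- [MM] J. Milnor, J. Moore, *On the structure of Hopf algebras*, Ann. of Math. 81 (1965).
- [Na] H. Nakajima, *Lectures on Hilbert schemes of points on surfaces*, Amer. Math. Soc. (1999).
- [Pi] T. Pirashvili, *Hodge decomposition for higher order Hochschild homology*, Ann. Sci. École Norm. Sup. 33 (2000).
- [QW] Z. Qin, W. Wang, *Integral operators and integral cohomology classes of Hilbert schemes*, Math. Ann. 331 (2005).
- [T1] B. Totaro, *The integral cohomology of the Hilbert scheme of two points*, Forum Math. Sigma 4 (2016); arXiv:1506.00968.
- [T2] B. Totaro, *The integral cohomology of the Hilbert scheme of points on a surface*, Forum Math. Sigma 8 (2020); arXiv:1912.13218.
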